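\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mainresult}{Main result}
\newtheorem*{assumptions}{Assumptions A}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title{The Smoluchowski--Kramers limit for the hyperbolic $\Phi^4_3$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

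\begin{document}

\begin{abstract}
We prove that the equilibrium dynamics of the damped cubic wave equation on $\T^3$, driven by space-time white noise, converge to the parabolic $\Phi^4_3$-model as the inertia tends to zero. The result holds at every coupling and is uniform in the lattice spacing used to define the equation.

The obstruction to uniformity is a logarithmic divergence in the Hessian of the parabolic resolvent. We identify the divergent part and show that the wave dynamics average it out.
\end{abstract}

\maketitle
\tableofcontents

\section*{The small-mass problem}

Let $\xi$ be space-time white noise, let $\lambda>0$, and consider
\begin{equation}\label{a}\tag{a}
\eps^2\partial_t^2u+\partial_tu+(1-\Delta)u+\lambda u^3-\infty\cdot u=\sqrt2\,\xi,\qquad (t,x)\in\R_+\times\T^3 .
\end{equation}
For $\eps>0$, this is the damped hyperbolic $\Phi^4_3$-model. For $\eps=0$, it is the parabolic $\Phi^4_3$-model. In both cases, the equilibrium law of $u$ is the $\Phi^4_3$-measure. The small-mass problem asks whether the first evolution converges to the second.

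\begin{mainresult}[Smoluchowski--Kramers limit, formal version]
Start \eqref{a} in equilibrium, with the same noise and the same initial position for all $\eps$. As $\eps\to0$, the solutions converge to the solution of the parabolic $\Phi^4_3$-model.
\end{mainresult}

The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Introduction}

The passage from Newtonian to overdamped dynamics goes back to Smoluchowski and Kramers, see \cite{Nel67}. For stochastic wave equations with function-valued solutions, it was established by Cerrai and Freidlin \cite{CF06}. In field theory, it connects the canonical stochastic quantization of \cite{RSS85} with the usual parabolic one.

For equations that require renormalization, the limit has been obtained in two dimensions. Fukuizumi, Hoshino, and Inui \cite{FHI22} treated the complex Klein--Gordon equation at equilibrium, and Zine \cite{Zin22} treated polynomial and sine-Gordon nonlinearities. To our knowledge, the three-dimensional cubic case has remained open.

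\begin{figure}[h]
\begin{tabular}{l|c}
Setting & Small-mass limit\\ \hline
Finite dimensions & \cite{Nel67}\\
Wave equations without renormalization & \cite{CF06}\\
Renormalized wave equations on $\T^2$ & \cite{FHI22,Zin22}\\
Cubic wave equation on $\T^3$ & Theorem \ref{thm:main}
\end{tabular}
\caption{Results on the Smoluchowski--Kramers limit.}
\end{figure}

The two-dimensional proofs rest on a local theory that is uniform in $\eps$. In three dimensions, the theories at the two endpoints have little in common. The parabolic equation was solved by Hairer \cite{Hai14}. For the undamped wave equation, Bringmann, Deng, Nahmod, and Yue \cite{BDNY24} constructed the Gibbs dynamics using random tensors and molecule estimates. (See \cite{Liu26} for recent work on universality in the fractional case.) A uniform local theory would have to cover both regimes, since \eqref{a} is parabolic at frequencies below $1/\eps$ and hyperbolic above. We avoid local theory and work with the invariance of the Gibbs measure and estimates at a fixed time.

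\subsection{Main results and methods}

Let $N\geq4$ be dyadic and $\Lambda=(N^{-1}\mathbb Z/\mathbb Z)^3$. We write $\int f=N^{-3}\sum_{x\in\Lambda}f(x)$ and $\la f,g\ra=\int fg$. The symbol of $1-\Delta$, where $\Delta$ is the nearest-neighbor Laplacian, is
\[
x_k=\omega_k^2=1+4N^2\sum_{i=1}^3\sin^2(\pi k_i/N),\qquad k\in(\mathbb Z/N\mathbb Z)^3 .
\]
Let $\mu$ be the probability measure on $\R^\Lambda$ with density proportional to $e^{-H}$, where
\[
H(u)=\frac12\la u,(1-\Delta)u\ra+\int\Big(\frac\lambda4u^4+\frac{\nu_N}2u^2\Big).
\]

\begin{assumptions}
The following hold uniformly in $N$.
\begin{enumerate}
\item[(A1)] $\nu_N=-3\lambda a_N+6\lambda^2b_N+O(1)$, where $a_N=\sum_kx_k^{-1}$ and $b_N=\sum_{k,l}(x_kx_lx_{k+l})^{-1}$.
\item[(A2)] There is a coupling of $u\sim\mu$ with the centered Gaussian field $z$ of covariance $(1-\Delta)^{-1}$ such that $\E\|u-z\|_{L^2}^q\lesssim_q1$ for all $q<\infty$.
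\end{enumerate}
\end{assumptions}

Condition (A1) is the standard renormalization. For the standard constants and every $\lambda>0$, condition (A2) is a theorem of Gubinelli and Hofmanov\'a \cite[Section 4]{GH21}, whose field is normalized differently by a factor $\sqrt2$.

Let $D$ be the gradient on $L^2(\Lambda)$, and let $y$ be $\sqrt2$ times a cylindrical Wiener process. For $0<\eps\le1$, the lattice version of \eqref{a} is
\begin{equation}\label{eq:wave}
du=\eps^{-1}v\,dt,\qquad dv=-\eps^{-1}DH(u)\,dt-\eps^{-2}v\,dt+\eps^{-1}dy .
\end{equation}
Its parabolic counterpart is
\begin{equation}\label{eq:heat}
du=-DH(u)\,dt+dy .
\end{equation}
We take $u(0)\sim\mu$ and an independent spatial white noise $v(0)$, so that both processes are stationary. Their $u$-components are denoted by $u_{\eps,N}$ and $u_{0,N}$. Lattice functions are identified with their trigonometric interpolants, and $\cC^s=B^s_{\infty,\infty}(\T^3)$.

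\begin{theorem}[Smoluchowski--Kramers limit]\label{thm:main}
Let $\lambda,\kappa>0$ and let Assumptions A hold. The laws of $(u_{\eps,N},y)$, where $0\le\eps\le1$, are tight in $C(\R_+;\cC^{-1/2-\kappa}\times\cC^{-3/2-\kappa})$. If $\eps_n\to0$ and $(N_n)$ is an arbitrary sequence, then
\[
\E F(u_{\eps_n,N_n},y)-\E F(u_{0,N_n},y)\longrightarrow0
\]
for every bounded continuous function $F$ on this space.
\end{theorem}

The next statement uses in addition the convergence of the parabolic lattice dynamics \cite{HM18,ZZ18}, in the following form. If $(U,y)$ is a limit in law of $(u_{0,N},y)$ as $N\to\infty$, then $U$ is the solution of a parabolic $\Phi^4_3$-equation with datum $U(0)$ and noise $\partial_ty$. In particular, $U$ is a measurable function of $(U(0),y)$. The bounded term in (A1) only affects the mass.

\begin{corollary}[Strong convergence]\label{cor:main}
Let \eqref{eq:wave} and \eqref{eq:heat} have the same noise and the same initial position. For all $T,\kappa>0$ and $q<\infty$,
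\[
\lim_{\eps\to0}\ \sup_N\ \E\sup_{0\le t\le T}\|u_{\eps,N}(t)-u_{0,N}(t)\|_{\cC^{-1/2-\kappa}}^q=0 .
\]
\end{corollary}

\begin{remark}
One may first send $N\to\infty$ and then $\eps\to0$. Thus every continuum limit of \eqref{eq:wave} converges to the parabolic model. We do not prove that the continuum limit at fixed $\eps$ is unique, and we only treat equilibrium data.
\end{remark}

\begin{remark}
In lattice units, \eqref{eq:wave} is a weakly anharmonic crystal with unit masses and friction $\gamma_N=(\eps N)^{-1}$. Its scaling limit is therefore parabolic whenever $N\gamma_N\to\infty$. This condition is necessary. If $\eps$ stays bounded below, the Fourier coefficients of every limit are $H^1$ in time.
\end{remark}

We now describe the argument. Let $g$ solve the parabolic resolvent equation and put $a=Dg$. The perturbed test function $g+\eps\la v,a\ra$ solves the hyperbolic resolvent equation up to the error $\la v,Da\,v\ra-\tr Da$. Friction makes this error small if $Da$ is bounded in the Hilbert--Schmidt norm. Perturbed test functions are classical (see \cite{RXZ20}), and Bochner's identity is a standard way of bounding such Hessians \cite{DMS15,CLW23}. Here, however, the Hilbert--Schmidt norm diverges like $\sqrt{\log N}$. The same divergence prevents the renormalized cube from being a random variable under the $\Phi^4_3$-measure \cite{GH21}. We deal with it in three steps.
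\begin{enumerate}
\item[(i)] \emph{Renormalized integration by parts.} We multiply vector fields by a weight $e^{\Theta}$, where $\Theta=\sum_M\Theta_M$ is essentially quadratic in $u$. Their divergences then become square integrable, uniformly in $N$. The constant $6\lambda^2b_N$ is exactly what this requires.
\item[(ii)] \emph{Structure of the Hessian.} We prove that $Da-aD\Theta$ is bounded in the Hilbert--Schmidt norm.
\item[(iii)] \emph{Averaging.} Each $aD\Theta_M$ produces a cubic term that oscillates under the wave dynamics. A normal form removes it, but the remainder contains the divergent force again. By (i), the divergent part of that force consists of the same cubic terms at much higher frequencies. A downward induction on $M$ closes the estimate.
\end{enumerate}

The exponential weight is modeled on \cite{HL15,JP23}. The decomposition in (ii) is para-controlled in the sense of \cite{GIP15}, and resembles the description of the Burgers generator in \cite{GP20}. Normal forms go back to \cite{Sha85}, and the use of invariance in place of a priori bounds to \cite{Bou94}. The gain from the oscillation of stochastic wave objects, obtained by counting nearly resonant frequencies, comes from \cite{GKO24} and, for cubic objects, from \cite{Bri24}. We need a weak lattice version of this count.

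\subsection{Overview}
Section \ref{sec:limit} derives the main results from two propositions, which correspond to (ii) and (iii). Sections \ref{sec:tools} and \ref{sec:objects} contain the estimates at a fixed time. Steps (i), (ii), and (iii) are carried out in Sections \ref{sec:ibp}, \ref{sec:parabolic}, and \ref{sec:hyperbolic}. The last two are independent of each other.

\subsection{Notation}
Implicit constants never depend on $N$ or $\eps$.

\emph{Parameters.} We fix $\eta=10^{-3}$ and a sufficiently small absolute constant $\delta>0$. In exponents, $C$ is independent of $\delta$. The letters $J,M,L$ denote dyadic numbers, and $\log J$ means $\log(2+J)$.

\emph{Norms.} We write $\|f\|_{L^q}$ for the norm on $\Lambda$ and $\|f\|_q=(\E\int|f|^q)^{1/q}$. The latter is also used for scalar random variables.

\emph{Frequencies.} Let $\chi\colon\R\to[0,1]$ be smooth, even, nonincreasing on $\R_+$, equal to $1$ on $[0,1]$, and zero beyond $2$. The multiplier $P_{\le K}$ has symbol $\chi(x_k/K^2)$. We set $P_1=P_{\le1}$ and $P_M=P_{\le M}-P_{\le M/2}$, and call the symbols $\psi_M$. We let $(e_j)$ be the real trigonometric orthonormal basis and $u_j=\la u,e_j\ra$.

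\emph{Lattice derivatives.} Translations are denoted by $\tau_h$. For the six unit vectors $e$, put $\nabla_ef=N(\tau_{e/N}f-f)$ and $\nabla f\cdot\nabla g=\frac12\sum_e\nabla_ef\,\nabla_eg$.

\emph{Vector fields.} A vector field is a smooth map $c\colon\R^\Lambda\to\R^\Lambda$ whose derivatives grow at most polynomially. For each $x$, the gradient $Dc(x)$ lies in $L^2(\Lambda)$, and $|Dc|(x)$ is its norm. We also view $Dc$ as an operator, so that $\|Dc\|_2^2=\E\|Dc\|_{\HS}^2$. The adjoint of $D$ in $L^2(\mu)$ is
\[
D^*c=\la DH,c\ra-\tr Dc .
\]

\section{The small-mass limit}\label{sec:limit}

The generators of \eqref{eq:heat} and \eqref{eq:wave} are
\[
\cL_0=-D^*D,\qquad \cL_\eps=\eps^{-1}A+\eps^{-2}S,
\]
where $A=\la v,D\ra-\la DH,D_v\ra$ and $S=\tr D_v^2-\la v,D_v\ra$. For an operator $B=B(u)$, put $\Psi(B)=\la v,Bv\ra-\tr B$. Every vector field satisfies
\begin{equation}\label{eq:Avc}
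A\la v,c\ra=\Psi(Dc)-D^*c .
\end{equation}

\subsection{The two main estimates}

In Section \ref{sec:objects} we construct vector fields $\Theta_M$ with values at frequency $\sim M$. They vanish for $M\gg N$ and satisfy $\|D\Theta_M\|_{200}\lesssim1$. For a vector field $\varphi$, define $\Psi_M[\varphi]=\Psi(\varphi D\Theta_M)$. Conditionally on $u$, this is a second Gaussian chaos. Hence
\begin{equation}\label{eq:Psistatic}
\|\Psi_M[\varphi]\|_q\lesssim_q\|\varphi D\Theta_M\|_q\qquad(q\ge2).
\end{equation}
For $s\in\{1,6\}$, let
\[
\|\varphi\|_{(s)}=\sup_J\big(J^{1/3}\|P_J\varphi\|_{24s/11}+J^{-1}\|P_JD\varphi\|_{2s}\big).
\]

\begin{proposition}[Structure of the Hessian]\label{prop:hessian}
Let $g\in C_c^\infty(\R^\Lambda)$ satisfy $\|g\|_\infty+\|\cL_0g\|_2\le1$, and let $a=Dg$. Then
\[
Da=B+\sum_MaD\Theta_M,\qquad \|B\|_2+\|a\|_{12/5}+\|a\|_{(1)}\lesssim1 .
\]
\end{proposition}

\begin{proposition}[Averaging]\label{prop:averaging}
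There is a constant $M_1$ with the following property. Let $\gamma\ge1$ and consider the stationary process with generator $A+\gamma S$. If $M\ge\max(M_1,\gamma^4)$, $s\in\{1,6\}$, and $t\geq 0$, then
\[
\Big\|\int_0^t\Psi_M[\varphi]\,dt'\Big\|_s\lesssim(1+t)M^{-\eta/3}\|\varphi\|_{(s)} .
\]
\end{proposition}

We also use the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ88}. The time reversal of \eqref{eq:wave} has generator $-\eps^{-1}A+\eps^{-2}S$. Adding It\^o's formulas for the two processes expresses $2\eps^{-2}\int_0^tSf$ as a sum of two martingales, each with quadratic variation $2\eps^{-2}\int_0^t\|D_vf\|_{L^2}^2$. Thus, for $q\ge2$,
\begin{equation}\label{eq:LZ}
\Big\|\int_0^tSf\,dt'\Big\|_q\lesssim_q\eps\sqrt t\,\big\|\|D_vf\|_{L^2}\big\|_q .
\end{equation}
Since $S\Psi(B)=-2\Psi(B)$, this gives
\begin{equation}\label{eq:friction}
\Big\|\int_0^t\Psi(B)\,dt'\Big\|_2\lesssim\eps\sqrt t\,\|B\|_2 .
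\end{equation}

\subsection{Convergence of resolvents}

For $\sigma>0$ and $h\in\R^\Lambda$, let
\[
\cR_\eps F(u,v)=\int_0^\infty e^{-\sigma t}\,\E_{u,v}\big[e^{i\la h,y(t)\ra}F(u(t),v(t))\big]\,dt,
\]
and define $\cR_0$ in the same way for \eqref{eq:heat}. By invariance, these operators have norm at most $1/\sigma$ on every $L^q$. They are the resolvents of
\[
\cL_\eps^h=\cL_\eps+2i\eps^{-1}\la h,D_v\ra-\|h\|_{L^2}^2,\qquad \cL_0^h=\cL_0+2i\la h,D\ra-\|h\|_{L^2}^2 .
\]

\begin{proposition}\label{prop:resolvent}
For every bounded $F=F(u)$, we have $\|\cR_\eps F-\cR_0F\|_1\lesssim\eps^{\eta/3}\|F\|_\infty$. The constant depends on $\sigma$ and on an upper bound for $\|h\|_{L^2}$.
\end{proposition}

\begin{proof}
Let $\|F\|_\infty=1$ and $g=\cR_0F$. Since $\|Dg\|_2^2\le\|g\|_2\|\cL_0g\|_2$, the resolvent equation gives $\|g\|_\infty+\|\cL_0g\|_2\lesssim1$. Cutting off and mollifying $g$ preserves these bounds and changes $(\sigma-\cL_0^h)g$ by an arbitrarily small amount in $L^2$. We may therefore assume that $g\in C_c^\infty$ and $F=(\sigma-\cL_0^h)g$. We apply Proposition \ref{prop:hessian} to the real and imaginary parts of $g$. By \eqref{eq:Avc},
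\[
(\sigma-\cL_\eps^h)\big(g+\eps\la v,a\ra\big)=F+\eps(\sigma+\|h\|_{L^2}^2)\la v,a\ra-\Psi(B)-\sum_M\Psi_M[a].
\]
As $\|\la v,a\ra\|_2\lesssim1$, it remains to estimate $\cR_\eps$ on the $\Psi$-terms. Each of them is bounded in $L^2$, because $\|aD\Theta_M\|_2\le\|a\|_{12/5}\|D\Theta_M\|_{12}$.

Freezing $e^{-\sigma t+i\la h,y(t)\ra}$ on intervals of length $\tau\le1$ and using stationarity, we obtain for every $f$ that
\[
\|\cR_\eps f\|_1\lesssim\tau^{-1}\Big\|\int_0^\tau f\,dt\Big\|_1+\tau^{1/2}\|f\|_2 .
\]
For $\Psi(B)$, and for $\Psi_M[a]$ with $M<\max(M_1,\eps^{-4})$, we use \eqref{eq:friction} and $\tau=\eps$. These terms contribute $O(\eps^{1/2}\log(1/\eps))$. For larger $M$, we rescale time and use Proposition \ref{prop:averaging} with $\gamma=1/\eps$. It gives $\|\int_0^\tau\Psi_M[a]\|_1\lesssim M^{-\eta/3}$. With $\tau=M^{-\eta/6}$, each term contributes $O(M^{-\eta/12})$, and their sum is $O(\eps^{\eta/3})$.
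\end{proof}

\subsection{Convergence of the dynamics}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Applying \eqref{eq:LZ} to $\la v,f\ra$ yields $\|\la u(t)-u(t'),f\ra\|_q\lesssim|t-t'|^{1/2}\|f\|_{L^2}$. The same bound holds for $\eps=0$, by the forward-backward decomposition of $\la u,f\ra$. By \eqref{eq:linear} below, we also have $\|\la u(t),f\ra\|_q\lesssim\|f\|_{H^{-1}}$. We take $f$ to be a Littlewood--Paley kernel and interpolate. Kolmogorov's criterion then bounds all moments of $u_{\eps,N}$ in $C^\theta([0,T];\cC^{-1/2-\kappa/2})$ for some $\theta>0$. This proves tightness.

Pass to a subsequence along which both laws converge. Let $F_0,\dots,F_m$ be bounded continuous cylinder functions, let $h_1,\dots,h_m$ be trigonometric polynomials, and let $0=t_0\le t_1\le\dots\le t_m$. The Laplace transform of
\[
\E\Big[F_0(u(0))\prod_{j=1}^me^{i\la h_j,y(t_j)-y(t_{j-1})\ra}F_j(u(t_j))\Big]
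\]
in the increments $t_j-t_{j-1}$ is $\E[F_0\cR_\eps F_1\cR_\eps\cdots\cR_\eps F_m]$, where the $j$-th resolvent has parameters $(\sigma_j,h_j)$. We replace $\cR_\eps$ by $\cR_0$ from right to left. By Proposition \ref{prop:resolvent} and the $L^1$-bound for $\cR_\eps$, the total error is $O(\eps^{\eta/3})$. The limiting expectations are continuous in the times and have the same Laplace transform, so they agree. These expectations determine the law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\eps_n\to0$, and pass to a subsequence along which $N_n$ is constant or tends to infinity. Let $(U',U,y)$ be a limit in law of $(u_{\eps_n,N_n},u_{0,N_n},y)$. Then $U'(0)=U(0)$, and $U=\mathcal S(U(0),y)$ for a measurable map $\mathcal S$. For constant $N_n$ this is the strong solvability of \eqref{eq:heat}, and otherwise it is the parabolic result quoted above. By Theorem \ref{thm:main}, $(U',y)$ and $(U,y)$ have the same law. Hence $U'=\mathcal S(U'(0),y)=U$. The moment bounds from the previous proof give convergence in $L^q$.
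\end{proof}

\section{Tools}\label{sec:tools}

\subsection{Correlation inequalities}
Let $G(x-x')=\E u(x)u(x')$ and let $U_4$ be the fourth cumulant of $u$. We use three classical facts.
\begin{itemize}
\item Gaussian domination \cite{FSS76}: if $\int f=0$, then $\E e^{\la u,f\ra}\le e^{\la f,(-\Delta)^{-1}f\ra/2}$.
\item The Griffiths and Lebowitz inequalities \cite{SG73,Leb74}: the two-point function is nonnegative, and
\[
0\le\Cov\big(u(x)u(x'),u(x'')^2\big)\le2\,\E[u(x)u(x'')]\,\E[u(x')u(x'')].
\]
These hold also when $\nu_N$ is replaced by any real function on $\Lambda$.
\item The first skeleton inequality \cite{BFS83}: $|U_4(x^1,\dots,x^4)|\le6\lambda\int\prod_{i=1}^4G(x^i-x)\,dx$.
\end{itemize}
Gaussian domination, together with (A2) for the zero mode, gives
\begin{equation}\label{eq:linear}
\|\la u,f\ra\|_q\lesssim_q\|f\|_{H^{-1}},\qquad 0\le\widehat G(k)\lesssim x_k^{-1},\qquad \E u(x)^2\le a_N+O(1).
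\end{equation}
By Hausdorff--Young, $\|G\|_{L^p}\lesssim_p1$ for $p<3$. The Hessian of $H$ is $1-\Delta+V$, where $V=3\lambda u^2+\nu_N$. By (A1), there is a constant $C_0$ such that
\begin{equation}\label{eq:EV}
\E V\le V_*:=6\lambda^2b_N+C_0 .
\end{equation}

\begin{lemma}\label{lem:square}
For all $q<\infty$ and $\theta>0$, we have $\|P_M(V-\E V)\|_q\lesssim_{q,\theta}M^{1+\theta}$.
\end{lemma}

\begin{proof}
Let $f$ be a translate of the kernel of $P_M$. Tilt $\mu$ by $\exp(t\int fu^2)$, let $G_t$ be the new covariance, and put $m(t)=\||f|^{1/2}G_t|f|^{1/2}\|_{\HS}$. The Griffiths and Lebowitz inequalities give the entrywise bound $|\partial_tG_t|\le2G_t|f|G_t$. Hence $|m'|\le2m^2$, and $m(t)\le2m(0)$ for $|t|\le1/(4m(0))$. They also bound the tilted variance of $\int fu^2$ by $2m(t)^2$. So the centered moment generating function is bounded on this interval, and $\|\int f(u^2-\E u^2)\|_q\lesssim_qm(0)$. Young's inequality gives $m(0)\le\|f\|_{L^{p'}}\|G\|_{L^p}\lesssim M^{3/p}$ for $2\le p<3$.
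\end{proof}

\subsection{Bochner's identity}
Two integrations by parts show that every vector field satisfies
\begin{equation}\label{eq:bochner}
\E(D^*c)^2=\E\big[\tr(Dc\,Dc)+\la c,(1-\Delta+V)c\ra\big].
\end{equation}
The Gaussian field $z$ satisfies the corresponding identity with $V=0$.

\subsection{Bilinear multipliers}
Given a scale $M\lesssim N$, we write $f_*=P_{\le M^{1+\delta}}f$. By \eqref{eq:linear} and Bernstein's inequality, and by interpolation with (A2),
\begin{equation}\label{eq:ustar}
\big\|\|u_*\|_{L^\infty}+\|z_*\|_{L^\infty}\big\|_q\lesssim_qM^{1/2+\delta},\qquad \|u_*-z_*\|_{400}\lesssim M^{1/2-c_0},
\end{equation}
where $c_0>0$ does not depend on $\delta$.

For a symbol $m(k,l)$, set $m[f,g](x)=\sum_{k,l}m(k,l)\hat f_k\hat g_le^{2\pi i(k+l)\cdot x}$. We say that $m$ has \emph{type} $M^\beta$ if it is smooth, $N$-periodic, supported where $\omega_k+\omega_l\lesssim M^{1+\delta^2}$, and satisfies $|\partial^\alpha m|\lesssim M^{\beta-|\alpha|+C\delta}$ for $|\alpha|\le20$. Its kernel is then bounded by $M^{\beta+6+C\delta}(1+M|x|+M|x'|)^{-20}$. For large $M$, it follows that
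\begin{equation}\label{eq:bilinear}
\|m[f,g]\|_{L^q}\lesssim M^{\beta+C\delta}\|f_*\|_{L^\infty}\|g_*\|_{L^q},\qquad
\big\||m[f,\cdot]|\big\|_{L^q}\lesssim M^{\beta+3/2+C\delta}\|f_*\|_{L^q}.
\end{equation}
Here $|m[f,\cdot]|(x)$ is the norm of the functional $g\mapsto m[f,g](x)$ on $L^2$.

\section{Stochastic objects}\label{sec:objects}

Three-wave resonances are the zeros of
\[
\Omega(k,l,j)=(x_k+x_l+x_j)^2-2(x_k^2+x_l^2+x_j^2)=\big((\omega_l+\omega_j)^2-\omega_k^2\big)\big(\omega_k^2-(\omega_l-\omega_j)^2\big).
\]
For $M$ larger than a suitable constant, put
\[
\chi_M(k,l)=\psi_M(k+l)\,\chi\Big(\frac{x_k+x_l}{M^{2+2\delta^2}}\Big)\Big(1-\chi\Big(\frac{\Omega(k,l,k+l)}{M^{4-\delta}}\Big)\Big).
\]
For the remaining $M$, put $\chi_M=0$. The symbol $\chi_M$ is symmetric and has type $1$. Since $|\omega_{k+l}-\omega_l|\le\omega_k$, on its support we have
\begin{equation}\label{eq:support}
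|\Omega(k,l,k+l)|\ge M^{4-\delta},\qquad \omega_k,\omega_l\gtrsim M^{1-\delta},\qquad \omega_{k+l}\sim M .
\end{equation}
The cutoffs remove only a small part of the variance of $P_MV$. This is the content of the next lemma, which is proved in the appendix.

\begin{lemma}[Counting estimate]\label{lem:count}
We have
\[
\sum_{k,l}\frac{\psi_M(k+l)}{x_kx_l}\lesssim M^2,\qquad \sum_{k,l}\frac{\psi_M(k+l)-\chi_M(k,l)}{x_kx_l}\lesssim M^{2-\delta^2}.
\]
\end{lemma}

Fix an even integer $n\ge3/\delta$ and let $\zeta_M(u)=\chi(\|M^{-1/2-\delta}u_*\|_{L^n}^n)$. On the support of $\zeta_M$, we have $\|u_*\|_{L^\infty}\lesssim M^{1/2+3\delta}$. Moreover $\|u_*\|_q\lesssim_qM^{(1+\delta)/2}$ for all $q$, so the probability that $\zeta_M\ne1$ decays faster than any power of $M$. Consequently, $1-\zeta_M$ and $D\zeta_M$ are $O(M^{-1000})$ in every $L^q$. We call terms containing these factors \emph{negligible}.

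Define
\begin{gather*}
\theta_M=-\frac{3\lambda\chi_M}{x_k+x_l+x_{k+l}},\qquad \Theta_M=\zeta_M\theta_M[u,u],\qquad Z_M=2\zeta_M\theta_M[u,(1-\Delta)u],\\
\Phi_M=\Delta^{-1}Z_M,\qquad Q_M=3\lambda\zeta_M\chi_M[u,u],\qquad R_M=P_M(V-\E V)-Q_M .
\end{gather*}
All of these fields have spatial frequency $\sim M$, and
\begin{equation}\label{eq:Theta}
Z_M+(1-\Delta)\Theta_M=-Q_M .
\end{equation}
Given $L\ge1$, we write $\Theta,Z,\Phi$ for the sums over $M>L$, and $R=V-\E V-\sum_{M>L}Q_M$. A bar denotes the expectation after replacing $u$ by $z$ and every $\zeta_M$ by $1$.

\begin{proposition}\label{prop:objects}
There is $\kappa_0>0$ such that the following hold uniformly in $L$.
\begin{enumerate}
\item[(i)] In the norm $\|\cdot\|_{200}$, the fields $\Theta_M,\Phi_M$ are $O(M^{-1})$, the field $D\Theta_M$ is $O(1)$, and $Z_M,Q_M$ are $O(M)$. Furthermore, $\|\Theta_M\|_{L^\infty}\lesssim M^{-1/2}$ for all $u$, and $\|D\Theta_M\|_{L^2\to L^6}$ is $O(M^{-1/3})$ in every $L^q(\mu)$.
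\item[(ii)] $\|R_M\|_{100}\lesssim M^{1-\kappa_0}$.
\item[(iii)] If $Y$ is one of $|\nabla\Theta|^2$, $\nabla\Theta\cdot\nabla\Phi$, $|D\Theta|^2$, then $\|P_J(Y-\overline Y)\|_{50}\lesssim\log^2J$.
\item[(iv)] $\overline{\nabla\Theta\cdot\nabla\Phi}=-\overline{|D\Theta|^2}$ and $\overline{|\nabla\Theta|^2}+\overline{|D\Theta|^2}=V_*+O(\log L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For the Gaussian polynomials, the $L^{200}$-bounds follow from Wick's formula, Lemma \ref{lem:count}, and hypercontractivity. By \eqref{eq:ustar} and \eqref{eq:bilinear}, replacing $z$ by $u$ costs a relative error $M^{-c_0+C\delta}$. Up to negligible terms, \eqref{eq:bilinear} and Bernstein's inequality give $\|D\Theta_M\|_{L^2\to L^6}\lesssim M^{-1/2+C\delta}$. They also give $\|\Theta_M\|_{L^\infty}\lesssim M^{-1+C\delta}$ for all $u$.

(ii) Let $M$ be large. Up to a negligible term, $R_M(0)$ is a centered quadratic form $\iint r(x,x')u(x)u(x')$ with symbol $3\lambda(\psi_M(k+l)-\chi_M)$. Its variance consists of pairings and a cumulant term. By \eqref{eq:linear} and Lemma \ref{lem:count}, the pairings contribute $O(M^{2-\delta^2})$. The function $r_1(x)=\int|r(x,x')|\,dx'$ is $O(M^{C\delta})$ in $L^1$ and $O(M^{3+C\delta})$ in $L^\infty$. By the skeleton inequality and the symmetry of $r$, the cumulant term is at most
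\[
6\lambda\|r_1*G^2\|_{L^2}^2\lesssim\|r_1\|_{L^{4/3}}^2\|G\|_{L^{8/3}}^4\lesssim M^{3/2+C\delta}.
\]
Thus $\|R_M\|_2\lesssim M^{1-\delta^2/2}$. By (i) and Lemma \ref{lem:square}, $\|R_M\|_{200}\lesssim M^{1+\theta}$ for every $\theta>0$. Now interpolate.

(iii) Expand $Y=\sum_{M,M'}Y_{M,M'}$. By (i), the terms with $M,M'\lesssim J^{10}$ contribute $O(\log^2J)$. Among the others, only those with $M\sim M'$ survive the projection $P_J$. For such a term, with the cutoffs removed, \eqref{eq:bilinear} bounds the $L^2$-gradient of $u\mapsto P_JY_{M,M'}(x)$ by
\[
J^{3/2}M^{-1/2+C\delta}\big(1+M^{-1/2}\|u_*\|_{L^\infty}\big)^3 .
\]
We use (A2) to replace $u$ by $z$, and the Gaussian $L^q$-Poincar\'e inequality to replace the result by its mean. Both errors are $O(M^{-1/4})$, which is summable.

(iv) Let $\theta=\sum_{M>L}\theta_M$ and $\tilde\chi=\sum_{M>L}\chi_M\in[0,1]$. Wick's formula gives
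\[
\overline{|D\Theta|^2}=2\sum_{k,l}\frac{(x_k+x_l)\theta^2}{x_kx_l}=\overline{\Theta Z}=-\overline{\nabla\Theta\cdot\nabla\Phi}
\]
and
\[
\overline{\Theta^2}+\overline{|\nabla\Theta|^2}+\overline{|D\Theta|^2}=18\lambda^2\sum_{k,l}\frac{\tilde\chi^2}{x_kx_l(x_k+x_l+x_{k+l})}.
\]
By Lemma \ref{lem:count}, replacing $\tilde\chi$ by $1$ costs $O(\log L)$. After symmetrizing in $k,l,-k-l$, the resulting sum equals $b_N/3$.
\end{proof}

\section{Renormalized integration by parts}\label{sec:ibp}

Let $w=w_L=e^\Theta$. By Proposition \ref{prop:objects}(i),
\begin{equation}\label{eq:w}
w\sim1,\qquad \|w-1\|_{L^\infty}\lesssim L^{-1/2},\qquad \|\tau_hw-w\|_{200}\lesssim|h|\log(1/|h|).
\end{equation}
Summation by parts gives the ground state formula
\begin{equation}\label{eq:ground}
\la wc,(-\Delta+V)wc\ra=\mathcal E(c)+\int Uw^2c^2,\qquad \mathcal E(c)=\frac12\sum_e\int w\,\tau_{e/N}w\,(\nabla_ec)^2,
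\end{equation}
where $U=V-w^{-1}\Delta w$. By Taylor expansion and \eqref{eq:Theta},
\begin{equation}\label{eq:U}
U=\E V+R-Z-\Theta-|\nabla\Theta|^2+O(N^{-1}|\nabla\Theta|^3).
\end{equation}
Since $\|\nabla\Theta\|_{200}+\|\nabla\Phi\|_{200}\lesssim\log N$, remainders of this kind are $O(1)$ in $\|\cdot\|_{50}$.

\begin{lemma}[Cancellation of the divergences]\label{lem:rho}
Let $\rho=w^2(U-\E V+V_*+|D\Theta|^2)$. For $1\le K\lesssim L$,
\[
\|P_{\le K}\rho\|_3\lesssim K\log^3L .
\]
Furthermore, $\E V=V_*+O(1)$.
\end{lemma}

\begin{proof}
The expression
\[
w^2Z+\nabla w^2\cdot\nabla\Phi=\frac N2\sum_e(w^2+\tau_{e/N}w^2)\nabla_e\Phi
\]
is a discrete divergence. Also, $\nabla_ew^2=2w^2\nabla_e\Theta+O(N^{-1}|\nabla\Theta|^2)$. Therefore
\[
\rho=w^2\big(V_*-|\nabla\Theta|^2+|D\Theta|^2+2\nabla\Theta\cdot\nabla\Phi+R-\Theta\big)-\frac N2\sum_e(w^2+\tau_{e/N}w^2)\nabla_e\Phi+\text{err},
\]
with $\|\text{err}\|_3\lesssim1$. By Proposition \ref{prop:objects}(iv), the Gaussian mean of the first four terms in the bracket is $O(\log L)$. By (i)--(iii), the $P_J$-projection of the whole bracket is bounded in $\|\cdot\|_6$ by a constant times
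\[
J^{1-\kappa_0}+J\mathbf 1_{J\lesssim L}+\mathbf 1_{J=1}\log L .
\]
Let $W$ be $w^2$ or one of its translates. Frequency supports and \eqref{eq:w} imply that
\[
\|P_{\le K}(Wf)\|_3\lesssim\sum_J\min(1,KJ^{-1}\log J)\,\|P_Jf\|_6 .
\]
We apply this to the bracket and to $f=\nabla_e\Phi$. In the second case the divergence costs a factor $K$. This proves the first claim.

For the second, take $L=K=1$ and apply \eqref{eq:bochner} to the vector field $w$. Since $\tr(Dw\,Dw)\le\|Dw\|_{\HS}^2$,
\[
0\le\E(D^*w)^2\le(\E V-V_*)\,\E\!\int w^2+O(1).
\]
Together with \eqref{eq:EV}, this completes the proof.
\end{proof}

In the next two lemmas, $K\ge2$ and $K^{100}\le L\le K^{10^6}$.

\begin{lemma}[Weighted Bochner inequality]\label{lem:completion}
If the values of the vector field $c$ have frequencies $\omega_k\lesssim K$, then
\[
\E\big(D^*(wc)\big)^2\le\E\big[\tr(Dc\,Dc)+\la c,(1-\Delta)c\ra\big]+O\big(K\log^3K\,\|c\|_3^2+L^{-1/4}\|Dc\|_2^2\big).
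\]
\end{lemma}

\begin{proof}
Write $D(wc)=B_1+B_2$, where $B_1=wDc$ and $B_2=wcD\Theta$. By \eqref{eq:w},
\[
\tr B_1^2=\tr(Dc\,Dc)+O(L^{-1/2}\|Dc\|_{\HS}^2).
\]
Since $B_1$ has rank $O(K^3)$,
\[
|\tr B_1B_2|\lesssim K^{3/2}\|Dc\|_{\HS}\|c\|_{L^3}\|D\Theta\|_{L^2\to L^6},
\]
which is acceptable by Proposition \ref{prop:objects}(i). Next, $\tr B_2^2\le\int w^2c^2|D\Theta|^2$. We insert these bounds and \eqref{eq:ground} into \eqref{eq:bochner}. The sum $\mathcal E(c)+\int w^2c^2$ equals $(1+O(L^{-1/2}))\la c,(1-\Delta)c\ra$. By \eqref{eq:EV}, what remains is at most $\E\int\rho c^2$. As $c^2$ has frequencies $O(K)$, Lemma \ref{lem:rho} applies.
\end{proof}

We define the renormalized nonlinear force on the modes $\omega_j\le K$ by
\[
X_j=D^*(we_j)-x_ju_j,\qquad X=\sum_{\omega_j\le K}X_je_j .
\]
The linear force $\sum_{\omega_j\le K}x_ju_je_j$ has size $K^{5/2}$ in $L^2$. The next lemma gains a power over this.

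\begin{lemma}[Renormalized force]\label{lem:force}
For every smooth scalar function $\alpha(u)$ that is constant or compactly supported,
\[
\|\alpha X\|_2\lesssim K^{9/4}\,[\alpha],\qquad [\alpha]:=\|\alpha\|_3+\big\|\|D\alpha\|_{L^2}\big\|_2 .
\]
\end{lemma}

\begin{proof}
Let $\beta_j=D^*(we_j)$. Then $D^*(w\alpha e_j)=\alpha\beta_j-\la D\alpha,we_j\ra$, so Lemma \ref{lem:completion} gives
\[
\E\alpha^2\beta_j^2\le x_j\E\alpha^2+O(K\log^3K)[\alpha]^2 .
\]
By the definition of $D^*$, \eqref{eq:linear}, and \eqref{eq:w},
\[
\E\alpha^2\beta_ju_j=\E\la we_j,D(\alpha^2u_j)\ra=\E\alpha^2+O(\omega_j^{-1})[\alpha]^2 .
\]
Expanding the square, we obtain
\[
\E\alpha^2X_j^2\le\E\alpha^2(x_j^2u_j^2-x_j)+O(K\log^3K)[\alpha]^2 .
\]
The sum $\sum_{\omega_j\le K}(x_j^2z_j^2-x_j)$ is $O(K^{7/2})$ in $L^3$. By (A2), replacing $z$ by $u$ changes it by $O(K^{9/2})$. The claim follows by summing over $j$.
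\end{proof}

\section{Parabolic theory}\label{sec:parabolic}

\begin{proof}[Proof of Proposition \ref{prop:hessian}]
We take $L=1$, so that $\Theta=\sum_M\Theta_M$, and write $a=wc$. Then $Da=B+aD\Theta$ with $B=wDc$. Our goal is to bound the finite quantity
\[
\cD=1+\|B\|_2^2+\E\|c\|_{H^1}^2 .
\]
Note that $\|a\|_2^2=-\E g\cL_0g\le1$.

\emph{Step 1: The energy identity.} The operator $Da$ is symmetric, and
\[
|Da|^2=|B|^2+\la D\Theta,D(a^2)\ra-a^2|D\Theta|^2 .
\]
Thus \eqref{eq:bochner}, \eqref{eq:ground}, and \eqref{eq:U} give
\[
\E(\cL_0g)^2=\|B\|_2^2+\E\,\mathcal E(c)+\E\int\Sigma a^2+\sum_M\ell_M(a^2),
\]
where
\[
\Sigma=1+\E V-|\nabla\Theta|^2-|D\Theta|^2+R-\Theta+O(N^{-1}|\nabla\Theta|^3),\qquad
\ell_M(\varphi)=\E\int\big(\la D\Theta_M,D\varphi\ra-Z_M\varphi\big).
\]
Consequently,
\begin{equation}\label{eq:energy}
\cD\lesssim1+\Big|\E\int\Sigma a^2\Big|+\sum_M|\ell_M(a^2)| .
\end{equation}

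\emph{Step 2: Bounds in terms of $\cD$.} Let $n=\|a\|_{L^2}$. Integration by parts gives
\[
\E n^3=\E\la na,Dg\ra=-\E\,g\big(n\cL_0g+n^{-1}\la a,Da\,a\ra\big).
\]
We have $|\la a,Da\,a\ra|\le n^2(\|B\|_{\HS}+\|a\|_{L^3}\|D\Theta\|_{L^2\to L^6})$. By Sobolev's inequality, $\|a\|_{L^3}\lesssim n^{1/2}\|c\|_{H^1}^{1/2}\lesssim\|c\|_{H^1}$. Hence $\|n\|_3^3\lesssim\cD^{1/2}\|n\|_3$, and so
\begin{equation}\label{eq:a1}
\|n\|_3\lesssim\cD^{1/4},\qquad \|a\|_{12/5}\lesssim\cD^{3/8}.
\end{equation}
Next, \eqref{eq:w} gives $\|\tau_ha-a\|_2\lesssim|h|\log(1/|h|)\cD^{1/2}$. Combining this with \eqref{eq:a1}, we obtain
\begin{equation}\label{eq:a2}
\|P_Ja\|_2\lesssim\frac{\log J}J\cD^{1/2},\qquad \|P_Ja\|_{24/11}\lesssim J^{-1/3}\cD^{7/16},\qquad \|P_J(a^2)\|_{12/11}\lesssim\frac{\log J}J\cD^{7/8}.
\end{equation}
For $M\gg J$, only the frequencies $\gtrsim M$ of $a$ contribute to $P_J(aD\Theta_M)$. Therefore
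\begin{equation}\label{eq:a3}
\|P_JDa\|_2\lesssim\cD^{1/2}\log J .
\end{equation}

\emph{Step 3: The term containing $\Sigma$.} By Proposition \ref{prop:objects} and Lemma \ref{lem:rho}, $\|P_J\Sigma\|_{12}\lesssim J^{1-\kappa_0}$. By \eqref{eq:a2}, $|\E\int\Sigma a^2|\lesssim\cD^{7/8}$.

\emph{Step 4: The terms $\ell_M$.} We split $a=a'+a''$, where $a'=P_{\le M^\eta}a$. Let $\varphi$ be $a$ or $a''$. In
\[
\ell_M(\varphi^2)=2\sum_J\E\int\varphi\la D\Theta_M,P_JD\varphi\ra-\E\int Z_M\varphi^2,
\]
the undifferentiated factor has frequency $\gtrsim J$ whenever $J\gg M$. In the last integral, at least one factor $\varphi$ has frequency $\gtrsim M$. We place $D\Theta_M$ and $Z_M$ in $L^{24}$ and use \eqref{eq:a2} and \eqref{eq:a3}. This gives
\begin{equation}\label{eq:ell1}
|\ell_M(a^2)|\lesssim\cD^{15/16}\log^2M,\qquad |\ell_M((a'')^2)|\lesssim M^{-\eta/4}\cD^{15/16}.
\end{equation}

Now let $M$ be large. Frequency supports give $\ell_M((a')^2)=0$ and $\ell_M(a'a'')=\ell_M(\varphi)$, where $\varphi=a'\tilde a$ and $\tilde a$ is a smooth projection of $a$ to frequencies $\sim M$. Let $K=M^{1+\delta}$, let $\tilde w=w_{\tilde L}$ with $\tilde L=M^{200}$, and let $X$ be the corresponding renormalized force. Up to a negligible term,
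\[
D\Theta_M(x)=\zeta_M\sum_{\omega_j\le K}t_j(x)e_j,\qquad t_j=2\theta_M[u,e_j].
\]
In $\la e_j,D\varphi\ra$ we replace $e_j$ by $\tilde we_j$, and we integrate by parts:
\[
\E\,\zeta_Mt_j\la\tilde we_j,D\varphi\ra=\E\,\varphi\big(\zeta_Mt_j(x_ju_j+X_j)-\la\tilde we_j,D(\zeta_Mt_j)\ra\big).
\]
We have $\zeta_M\sum_jt_jx_ju_j=Z_M$. Also $\sum_j\la e_j,Dt_j\ra=0$, because $\theta_M(k,-k)=0$. All terms containing $\tilde w-1=O(M^{-100})$ or $D\zeta_M$ add up to $O(M^{-1}\cD)$. Thus
\[
\ell_M(\varphi)=2\,\E\int\tilde a\,a'\,\zeta_M\theta_M[u,X]+O(M^{-1}\cD).
\]
The field $a'$ has $O(M^{3\eta})$ Fourier coefficients $\alpha$. By \eqref{eq:a1} and \eqref{eq:a3}, each satisfies $[\alpha]\lesssim\cD^{1/2}\log M$. Using \eqref{eq:bilinear}, \eqref{eq:a2}, and Lemma \ref{lem:force}, we conclude that
\begin{equation}\label{eq:ell2}
|\ell_M(a'a'')|\lesssim M^{3\eta}\cdot M^{-1}\cdot M^{-3/2}\cdot M^{9/4}\cdot M^{C\delta}\cD\lesssim M^{-1/5}\cD .
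\end{equation}

\emph{Step 5: Conclusion.} We use the first bound in \eqref{eq:ell1} for $M\le M_0$. For $M>M_0$, we use the second bound and \eqref{eq:ell2}. Then \eqref{eq:energy} becomes
\[
\cD\lesssim M_0\cD^{15/16}+M_0^{-1/5}\cD .
\]
Choosing $M_0$ large gives $\cD\lesssim1$. The proposition follows from \eqref{eq:a1}--\eqref{eq:a3}.
\end{proof}

\section{Hyperbolic theory}\label{sec:hyperbolic}

In this section, $(u,v)$ is the stationary solution of
\[
du=v\,dt,\qquad dv=-DH(u)\,dt-\gamma v\,dt+\sqrt\gamma\,dy ,
\]
and $M\ge\max(M_1,\gamma^4)$. Put $t_M=M^{-1/4}$. We prove the following statement by downward induction on $M$:
\begin{equation}\label{eq:IH}\tag{$\mathrm D_M$}
\Big\|\frac1{t_M}\int_0^{t_M}\Psi_M[e_p]\,dt\Big\|_1\le M^{-1/5}\qquad\text{whenever }\omega_p\le M^\eta .
\end{equation}
It holds for $M\gg N$, since then $\Theta_M=0$. The implicit constants below do not depend on $M_1$.

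\subsection{Random coefficients}

\begin{lemma}\label{lem:weighted}
If \eqref{eq:IH} holds, then so does the estimate of Proposition \ref{prop:averaging} at the scale $M$.
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{(s)}=1$ and $\varphi'=P_{\le M^\eta/2}\varphi$. By \eqref{eq:Psistatic},
\[
\|\Psi_M[\varphi-\varphi']\|_{2s}\lesssim\|\varphi-\varphi'\|_{24s/11}\|D\Theta_M\|_{24s}\lesssim M^{-\eta/3}.
\]
Write $\Psi_M[\varphi']=\sum_p\varphi'_p\Psi_M[e_p]$, a sum of $O(M^{3\eta})$ terms. We have $\|\varphi'_p\|_{2s}\lesssim1$. Since $\partial_t\varphi'_p=\la v,D\varphi_p'\ra$, we also have
\[
\|\varphi'_p(t)-\varphi'_p(0)\|_{2s}\lesssim t M^\eta .
\]
By \eqref{eq:Psistatic}, $\|\Psi_M[e_p]\|_{200}\lesssim1$. Interpolation with \eqref{eq:IH} bounds its average over $[0,t_M]$ by $O(M^{-1/70})$ in $L^{12}$. Freezing the coefficients, we obtain
\[
\Big\|\frac1{t_M}\int_0^{t_M}\Psi_M[\varphi']\,dt\Big\|_s\lesssim M^{3\eta}\big(M^{-1/70}+M^{\eta-1/4}\big)\lesssim M^{-\eta/3}.
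\]
We now divide $[0,t]$ into intervals of length $t_M$ and use stationarity. A last incomplete interval contributes $O(t_MM^{3\eta})$.
\end{proof}

\subsection{Renormalized velocities}

Assume $(\mathrm D_{M'})$ for all $M'>M$. Let $K=M^{1+\delta}$, $L=M^{10^6}$, and $w=w_L$, and let $X$ be the renormalized force. For $\omega_j\le K$, define
\[
W_j(t)=\int_0^t\big(D^*e_j-D^*(we_j)\big)\,dt',\qquad \tilde v_j=v_j+W_j .
\]
Since $\la DH,e_j\ra=D^*e_j$,
\begin{equation}\label{eq:vtilde}
d\tilde v_j=-(x_ju_j+X_j)\,dt-\gamma v_j\,dt+\sqrt\gamma\,dy_j .
\end{equation}

\begin{lemma}\label{lem:W}
For $0\le t\le1$, we have $\|W_j(t)\|_6\lesssim M^{-300}$.
\end{lemma}

\begin{proof}
Let $b=(w-1)e_j$. By \eqref{eq:Avc},
\[
D^*e_j-D^*(we_j)=A\la v,b\ra-\sum_{M'>L}\Psi_{M'}[we_j].
\]
It\^o's formula for $\la v,b\ra$ and the bound $\|b\|_{L^\infty}\lesssim L^{-1/2}$ show that the time integral of the first term is $O(\gamma L^{-1/2})$ in $L^6$.

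By \eqref{eq:w}, $\|P_J(we_j)\|_{200}\lesssim KJ^{-1}\log J$. As in \eqref{eq:a3}, this implies $\|P_JD(we_j)\|_{12}\lesssim K\log J$. Thus $\|we_j\|_{(6)}\lesssim M^2$. By the induction hypothesis and Lemma \ref{lem:weighted}, the sum over $M'$ contributes $O(M^2L^{-\eta/3})$.
\end{proof}

\subsection{The normal form}

By taking real and imaginary parts, we may work with $e^{2\pi ip\cdot x}$ in place of $e_p$. Up to a negligible term, the quantity to be averaged is
\[
\Psi=\sum_{k_1+k_2+k_3+p=0}m\,\hat u_{k_1}\hat v_{k_2}\hat v_{k_3},\qquad m=2\theta_M(k_1,k_2).
\]
By \eqref{eq:support} and $\omega_p\le M^\eta$, all three frequencies are $\gtrsim M^{1-\delta}$, and $|\Omega(k_1,k_2,k_3)|\ge M^{4-\delta}/2$. No two of the frequencies sum to zero, since the third would then be $-p$. In particular, the trace in the definition of $\Psi_M$ vanishes.

Write $x_i=x_{k_i}$ and set
\begin{gather*}
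m_0=\frac{(x_1-x_2-x_3)\,m}{\Omega(k_1,k_2,k_3)},\qquad \varsigma=\frac{(x_1+x_2+x_3)m_0+m}2,\\
m_1=\varsigma-x_1m_0-m,\qquad m_2=\varsigma-x_2m_0,\qquad m_3=\varsigma-x_3m_0 .
\end{gather*}
The symbol $m_0$ has type $M^{-4}$, and $m_1,m_2,m_3$ have type $M^{-2}$. Direct substitution shows that
\[
m_2+m_3-x_1m_0=m,\qquad m_1+m_3=x_2m_0,\qquad m_1+m_2=x_3m_0,\qquad \sum_{i=1}^3x_im_i=0 .
\]
Define $\Gamma=\Gamma_3(v)+\la v,c(u)\ra$ by
\begin{align*}
\Gamma_3(v)&=\sum m_0\,\hat v_{k_1}\hat v_{k_2}\hat v_{k_3},\\
\la v,c(u)\ra&=\sum\big(m_1\hat v_{k_1}\hat u_{k_2}\hat u_{k_3}+m_2\hat u_{k_1}\hat v_{k_2}\hat u_{k_3}+m_3\hat u_{k_1}\hat u_{k_2}\hat v_{k_3}\big).
\end{align*}
The four identities and the absence of pairings give
\begin{equation}\label{eq:normal}
\la v,D\Gamma\ra-\la(1-\Delta)u,D_v\Gamma\ra=\Psi,\qquad \la(1-\Delta)u,c\ra=0,\qquad \tr Dc=\tr D_v^2\Gamma=0 .
\end{equation}
From now on, $\Psi$, $\Gamma$, and $c$ denote real or imaginary parts. By Wick's formula in $v$ and \eqref{eq:bilinear},
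\begin{equation}\label{eq:Gamma}
\|\Gamma\|_2+\|D_v\Gamma\|_2+\|c\|_3\lesssim M^{-1+C\delta},\qquad \|Dc\|_2\lesssim M^{C\delta}.
\end{equation}

\begin{lemma}[Nonlinear remainder]\label{lem:remainder}
We have $\|\la X,D_v\Gamma\ra\|_2\lesssim M^{-1/4+C\delta}$.
\end{lemma}

\begin{proof}
Conditionally on $u$, the term $\la X,D_v\Gamma_3\ra$ is a centered second chaos. Its variance is at most $M^{-5+C\delta}\|X\|_{L^2}^2$. Lemma \ref{lem:force} with $\alpha=1$ gives the required bound.

For the other term, \eqref{eq:normal} and the definition of $X$ give
\[
\la X,c\ra=D^*(wc)+\tr\big((w-1)Dc\big).
\]
The trace is $O(M^{-1})$ in $L^2$ by \eqref{eq:w}. By Lemma \ref{lem:completion} and \eqref{eq:Gamma},
\[
\E\big(D^*(wc)\big)^2\le\E\big[\tr(Dc\,Dc)+\la c,(1-\Delta)c\ra\big]+O(M^{-1+C\delta}).
\]
We replace $u$ by $z$ in the expectation on the right. By \eqref{eq:bilinear} and (A2), both $\|Dc(u)-Dc(z)\|_{\HS}$ and $\|c(u)-c(z)\|_{H^1}$ are $O(M^{-1/2+C\delta})$ in $L^2$. The replacement therefore costs $O(M^{-1/2+C\delta})$. By the Gaussian version of \eqref{eq:bochner}, the resulting expectation is
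\[
\E\big(\la(1-\Delta)z,c(z)\ra-\tr Dc(z)\big)^2 ,
\]
which vanishes by \eqref{eq:normal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:averaging}]
We apply It\^o's formula to $\Gamma(u,\tilde v)$, using \eqref{eq:vtilde}. The function $\Gamma$ is a cubic polynomial in $O(K^3)$ variables with bounded coefficients. By Lemmas \ref{lem:force} and \ref{lem:W}, replacing $\tilde v$ by $v$ in every resulting term therefore costs $O(M^{-100})$ in $L^1$. By \eqref{eq:normal}, for $t\le1$,
\[
\int_0^t\Psi\,dt'=\Gamma\Big|_0^t+\int_0^t\la X+\gamma v,D_v\Gamma\ra\,dt'-\sqrt\gamma\int_0^t\la D_v\Gamma,dy\ra+O(M^{-100}).
\]
Here $\la v,D_v\Gamma\ra=3\Gamma_3+\la v,c\ra$ is $O(M^{-1+C\delta})$ in $L^2$. We use \eqref{eq:Gamma}, Lemma \ref{lem:remainder}, and $\gamma\le M^{1/4}$ to obtain
\[
\Big\|\frac1{t_M}\int_0^{t_M}\Psi\,dt\Big\|_1\lesssim\big(t_M^{-1}+\gamma+(\gamma/t_M)^{1/2}\big)M^{-1+C\delta}+M^{-1/4+C\delta}\lesssim M^{-1/4+C\delta}.
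\]
If $\delta$ is small and $M_1$ is large, this implies \eqref{eq:IH} and closes the induction. The proposition now follows from Lemma \ref{lem:weighted}.
\end{proof}

\appendix
\section{Proof of the counting estimate}

\begin{proof}[Proof of Lemma \ref{lem:count}]
We represent frequencies in $(-N/2,N/2]^3$, where $\omega_k\sim1+|k|$. The first estimate follows from the bound $\sum_k(x_kx_{q-k})^{-1}\lesssim\omega_q^{-1}$. For the second, we may assume that $1\ll M\lesssim N$.

If $x_k+x_l\ge M^{2+2\delta^2}$ and $\omega_{k+l}\sim M$, then $\omega_k\sim\omega_l\gtrsim M^{1+\delta^2}$. This region contributes $O(M^3\cdot M^{-1-\delta^2})$.

It remains to treat the set $E$ of pairs $(k,l)\in[-r,r]^6$, where $r=\min(N/2,M^{1+\delta^2})$, such that $|\Omega(k,l,k+l)|\le2M^{4-\delta}$. We view $\Omega(k,l,k+l)$ as a function on the real cube. At $k=(r/2,0,0)$ and $l=(0,r/2,0)$ we have $x_{k+l}=x_k+x_l-1$, and so
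\[
\Omega(k,l,k+l)=4x_kx_l-1\gtrsim r^4\gtrsim M^4 .
\]
The substitutions $k_i\mapsto\tan(\pi k_i/2N)$ and $l_i\mapsto\tan(\pi l_i/2N)$ are bi-Lipschitz after rescaling. They turn $\Omega$ into a polynomial of bounded degree divided by a factor comparable to one. By the multivariate Remez inequality \cite{BG73}, the set $\{|\Omega|\lesssim M^{4-\delta}\}$ has volume $O(r^6M^{-c\delta})$ in the cube, for an absolute constant $c>0$. Since $|\nabla\Omega|\lesssim r^3\ll M^{4-\delta}$, the same bound holds for $\#E$. Finally, H\"older's inequality gives
\[
\sum_{(k,l)\in E}\frac1{x_kx_l}\le(\#E)^{1/5}\Big(\sum_{|k|,|l|\lesssim r}(x_kx_l)^{-5/4}\Big)^{4/5}\lesssim r^2M^{-c\delta/5}.
\]
This is $O(M^{2-\delta^2})$ for small $\delta$.
\end{proof}

\begin{thebibliography}{BDNY24}

\bibitem[Bou94]{Bou94} J. Bourgain. Periodic nonlinear Schr\"odinger equation and invariant measures. \emph{Comm. Math. Phys.} 166, 1994.

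\bibitem[Bri24]{Bri24} B. Bringmann. Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: Dynamics. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem[BDNY24]{BDNY24} B. Bringmann, Y. Deng, A. R. Nahmod, and H. Yue. Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation. \emph{Invent. Math.} 236, 2024.

\bibitem[BG73]{BG73} Yu. A. Brudnyi and M. I. Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR-Izv.} 7, 1973.

\bibitem[BFS83]{BFS83} D. C. Brydges, J. Fr\"ohlich, and A. D. Sokal. The random-walk representation of classical spin systems and correlation inequalities II. The skeleton inequalities. \emph{Comm. Math. Phys.} 91, 1983.

\bibitem[CLW23]{CLW23} Y. Cao, J. Lu, and L. Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.} 247, 2023.

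\bibitem[CF06]{CF06} S. Cerrai and M. Freidlin. On the Smoluchowski--Kramers approximation for a system with an infinite number of degrees of freedom. \emph{Probab. Theory Related Fields} 135, 2006.

\bibitem[DMS15]{DMS15} J. Dolbeault, C. Mouhot, and C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.} 367, 2015.

\bibitem[FSS76]{FSS76} J. Fr\"ohlich, B. Simon, and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.

\bibitem[FHI22]{FHI22} R. Fukuizumi, M. Hoshino, and T. Inui. Non relativistic and ultra relativistic limits in 2D stochastic nonlinear damped Klein--Gordon equation. \emph{Nonlinearity} 35, 2022.

\bibitem[GH21]{GH21} M. Gubinelli and M. Hofmanov\'a. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. \emph{Comm. Math. Phys.} 384, 2021.

\bibitem[GIP15]{GIP15} M. Gubinelli, P. Imkeller, and N. Perkowski. Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3, 2015.

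\bibitem[GKO24]{GKO24} M. Gubinelli, H. Koch, and T. Oh. Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem[GP20]{GP20} M. Gubinelli and N. Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[Hai14]{Hai14} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198, 2014.

\bibitem[HL15]{HL15} M. Hairer and C. Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.} 20, 2015.

\bibitem[HM18]{HM18} M. Hairer and K. Matetski. Discretisations of rough stochastic PDEs. \emph{Ann. Probab.} 46, 2018.

\bibitem[JP23]{JP23} A. Jagannath and N. Perkowski. A simple construction of the dynamical $\Phi^4_3$ model. \emph{Trans. Amer. Math. Soc.} 376, 2023.

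\bibitem[Leb74]{Leb74} J. L. Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.} 35, 1974.

\bibitem[Liu26]{Liu26} R. Liu. Weak universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model. arXiv:2610.15135.

\bibitem[LZ88]{LZ88} T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem[Nel67]{Nel67} E. Nelson. \emph{Dynamical theories of Brownian motion}. Princeton University Press, 1967.

\bibitem[RXZ20]{RXZ20} M. Rousset, Y. Xu, and P.-A. Zitt. A weak overdamped limit theorem for Langevin processes. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 17, 2020.

\bibitem[RSS85]{RSS85} S. Ryang, T. Saito, and K. Shigemoto. Canonical stochastic quantization. \emph{Progr. Theoret. Phys.} 73, 1985.

\bibitem[Sha85]{Sha85} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} 38, 1985.

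\bibitem[SG73]{SG73} B. Simon and R. B. Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} 33, 1973.

\bibitem[ZZ18]{ZZ18} R. Zhu and X. Zhu. Lattice approximation to the dynamical $\Phi^4_3$ model. \emph{Ann. Probab.} 46, 2018.

\bibitem[Zin22]{Zin22} Y. Zine. Smoluchowski--Kramers approximation for the singular stochastic wave equations in two dimensions. arXiv:2206.08717.

\end{thebibliography}
\end{document}
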